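\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\setlist[enumerate]{leftmargin=1cm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\QZ}{QZ}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\Hi}{H^{(\infty)}}
\newcommand{\Hp}{{}^{+}\!H}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\reptitle}{}
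\newtheorem*{repinner}{\reptitle}
\newenvironment{reptheorem}[1]{\renewcommand{\reptitle}{Theorem \ref{#1}}\begin{repinner}}{\end{repinner}}

\title[Normal Subgroups of Locally Semiprimitive Groups]{Normal Subgroups of Locally Semiprimitive \\ Groups Acting on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a closed, non-discrete, locally semiprimitive automorphism group of a locally finite tree. We show that every non-discrete normal subgroup of $H$, closed or not, contains $H^{(\infty)}$, and that the Burger--Mozes subquotient of $H$ is a finite direct product of abstractly simple groups. This removes local primitivity from the decomposition theorem of Burger--Mozes and Tornier and strengthens its conclusion. We then show that the hypotheses are sharp. First, the theory fails for every transitive local action that is not semiprimitive. Second, the decomposition fails on graphs other than trees, even for primitive local actions. Our construction also yields a compactly generated, topologically simple, locally compact group with a proper dense normal subgroup, and answers two questions of Caprace--Monod.
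\end{abstract}

\maketitle

\section*{Introduction}

Compactly generated, topologically simple groups are among the basic pieces of totally disconnected, locally compact (t.d.l.c.) groups. It is hard to say how these pieces fit together, because a product of closed normal subgroups need not be closed. For instance, Caprace--Monod \cite[Corollary D]{CM11} show that a compactly generated, characteristically simple t.d.l.c. group which is neither compact nor discrete is a \emph{quasi-product} of topologically simple groups: The direct product of finitely many such closed normal subgroups injects into it with dense image. They ask whether the image can be proper.

The same issue arises for groups acting on graphs. Let $\Gamma$ be a locally finite, connected graph and $H\le\Aut(\Gamma)$ closed and non-discrete. We write $\Hi$ for the intersection of the open finite-index subgroups of $H$, and $\QZ(H)$ for the \emph{quasi-center}, the set of elements with open centralizer. Throughout, normal subgroups are not assumed to be closed, and the words \emph{simple} and \emph{perfect} refer to the abstract group.

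\vspace{0.2cm}
When $H$ is locally quasiprimitive, Burger--Mozes \cite{BM00} prove that every \emph{closed} normal subgroup of $H$ lies in the discrete group $\QZ(H)$ or contains the cocompact group $\Hi$, and that the subquotient $\Hi/\QZ(\Hi)$ has finitely many minimal closed normal subgroups, all topologically simple. Tornier \cite[Theorem 2.14]{Tor23} extends this to locally semiprimitive groups, see also Caprace--Le Boudec \cite[Section 6.2]{CB19}. The last part of both structure theorems states that the subquotient is a \emph{direct} product of topologically simple groups. It requires two further hypotheses: $\Gamma$ is a tree and $H$ is locally primitive. We show that the second one is superfluous and that the conclusions hold for the underlying abstract groups.

\begin{reptheorem}{thm:structure}
Let $T$ be a locally finite tree and let $H\le\Aut(T)$ be closed, non-discrete and locally semiprimitive. Then
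\begin{enumerate}[(i)]
 \item every normal subgroup of $H$ is contained in $\QZ(H)$ or contains $\Hi$,
 \item $\Hi$ is perfect, and
 \item $\Hi/\QZ(\Hi)$ is, as a topological group, the direct product of finitely many $H$-conjugate, non-discrete, compactly generated, simple groups.
\end{enumerate}
\end{reptheorem}

Criteria for abstract simplicity were previously obtained by Tits \cite{Tit70} from an independence property, and by Caprace--Reid--Willis \cite{CRW17} from assumptions on compact open subgroups. The closest earlier work on trees that we know of is \cite[Appendix B]{CRW17}. It concerns locally quasiprimitive and boundary-transitive groups which are assumed to be topologically simple.

The main step towards Theorem \ref{thm:structure} is Proposition \ref{prop:locally_normal}, which finds a compact subgroup with open normalizer inside an abstract normal subgroup and makes no use of trees. As a by-product, a non-discrete, compactly generated, topologically simple t.d.l.c. group is simple if and only if its infinite commensurated compact subgroups are open (Corollary \ref{cor:criterion}). In \cite{CRW17}, this is proved for groups with non-trivial centralizer lattice or a topologically finitely generated compact open subgroup.

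\vspace{0.2cm}
In Section \ref{sec:sharp}, we turn to the remaining hypotheses. By \cite[Theorem 4.4]{Tor23}, there are some transitive local actions which allow for a non-discrete quasi-center. In fact, semiprimitivity is the exact boundary of the theory.

\begin{reptheorem}{thm:local_sharp}
Let $F$ be a transitive permutation group of finite degree $d\ge 3$ that is not semiprimitive. Then there is a closed, vertex-transitive group $H\le\Aut(T_{d})$ with local action $F$ such that $\QZ(H)$ is non-discrete and $\Hi$ is not cocompact.
\end{reptheorem}

This is a non-discrete counterpart of the theorem of Poto\v{c}nik--Spiga--Verret \cite{PSV12} that transitive graph-restrictive groups are semiprimitive.

Since the other parts of Burger--Mozes theory hold on all locally finite, connected graphs, one would like Theorem \ref{thm:structure} to do so too. It does when $\Hi$ is replaced with a canonical dense subgroup, see Corollary \ref{cor:graphs}. As stated, it does not.

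\begin{reptheorem}{thm:graph_sharp}
There is a locally finite, connected graph $\Gamma$ and a closed, non-discrete group $H\le\Aut(\Gamma)$ with $\QZ(H)=\{1\}$ which is locally
\begin{enumerate}[(i)]
 \item semiprimitive, and $\Hi$ is topologically simple but maps onto $\bbZ_{p}/\bbZ$.
 \item primitive, and $\Hi$ is a quasi-product of at least two topologically simple groups but has no non-trivial direct product decomposition.
\end{enumerate}
Here, $p$ is any given prime. In both cases, $\Hi$ is compactly generated and topologically characteristically simple.
\end{reptheorem}

Part (i) provides a non-discrete, compactly generated, topologically simple t.d.l.c. group which is not simple, nor even perfect. This answers \cite[Question II.10]{CM11} and \cite[Question 1]{CRW17}. Part (ii) answers \cite[Question II.9]{CM11}, and shows that the decomposition theorem of Burger--Mozes does require a tree.

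\section{Preliminaries}

In this section, we fix notation and state the results that we rely on. Commutators are $[g,h]:=ghg^{-1}h^{-1}$.

\subsection{Permutation Groups and Graphs}\label{sec:graphs}

A permutation group is \emph{semiregular} if its point stabilizers are trivial. A transitive permutation group is \emph{semiprimitive} if each of its normal subgroups is transitive or semiregular. Primitive groups and regular groups are examples.

Graphs $\Gamma=(V,E)$ are as in \cite{Ser03}, so $E$ consists of oriented edges, and $E(x)$ is the set of edges with origin $x$. The $d$-regular tree is denoted by $T_{d}$. Automorphism groups carry the permutation topology. The \emph{local action} of $H\le\Aut(\Gamma)$ at $x\in V$ is the permutation group induced by $H_{x}$ on $E(x)$, and $H$ is \emph{locally} semiprimitive (primitive, transitive) if all its local actions are.

Let $\Gamma$ be locally finite and connected, and let $H\le\Aut(\Gamma)$ be closed. Then vertex and edge stabilizers in $H$ are compact and open. If $H$ is locally transitive, then the open subgroup $\Hp$ generated by all vertex stabilizers has index at most $2$, is transitive on geometric edges, and is generated by $H_{x}$ and $H_{y}$ for any edge $e=(x,y)$. In particular, $H$ and its closed cocompact subgroups are compactly generated. When $\Gamma$ is a tree, we have $\Hp=H_{x}\ast_{H_{e}}H_{y}$ by \cite[I.4.1]{Ser03}.

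The lifts of the elements of $H$ to the universal covering tree of $\Gamma$ form a closed group $\widetilde{H}$ with the same local actions as $H$. The natural surjection $\rho:\widetilde{H}\to H$ has discrete kernel and restricts to topological isomorphisms between vertex stabilizers. Therefore, a subgroup $N\le H$ is discrete if and only if $\rho^{-1}(N)$ is. Also, $\rho^{-1}(\QZ(H))=\QZ(\widetilde{H})$: If $\rho(h)\in\QZ(H)$, then the continuous map $u\mapsto[h,u]$ sends an identity neighbourhood into $\ker\rho$, and hence a smaller one to $1$.

\subsection{Burger--Mozes Theory}

The following combines Lemmas 2.9 and 2.10, Proposition 2.11 and Corollary 2.13 of \cite{Tor23}. The quasiprimitive case is in \cite{BM00}.

\begin{theorem}\label{thm:bm}
Let $\Gamma=(V,E)$ be a locally finite, connected graph and let $H\le\Aut(\Gamma)$ be closed, non-discrete and locally semiprimitive.
\begin{enumerate}[(i)]
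 \item\label{item:bm_orbits} A normal subgroup of $H$ acts freely on $E$ or has finitely many orbits on $E$.
 \item\label{item:bm_qz} $\QZ(H)$ acts freely on $E$ and contains every discrete normal subgroup of $H$. Moreover, $\QZ(\Hi)=\QZ(H)\cap\Hi$.
 \item\label{item:bm_infty} $\Hi$ is cocompact, non-discrete and topologically perfect. It is contained in every non-discrete closed normal subgroup of $H$.
 \item\label{item:bm_minimal} $\Hi/\QZ(\Hi)$ has minimal non-trivial closed normal subgroups. There are finitely many of them, and they are $H$-conjugate and topologically simple.
\end{enumerate}
\end{theorem}

By \ref{item:bm_qz}, a normal subgroup of $H$ is discrete if and only if it acts freely on $E$, if and only if it is contained in $\QZ(H)$.

We also use two elementary facts about a topologically simple t.d.l.c. group $M$. If $M$ is non-abelian, no two non-trivial normal subgroups of $M$ commute, as both are dense. If $M$ is non-discrete, it has no compact open normal subgroup, as it would otherwise be an infinite profinite group.

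\section{Structure Theory of Abstract Normal Subgroups}\label{sec:structure}

We pass from abstract to closed normal subgroups in two steps. The first produces a compact subgroup, and the second shows that its normal closure is closed.

\subsection{Compact Subgroups of Normal Subgroups}

We solve a commutator equation of fixed length by successive approximation. This strategy is familiar from the work of Nikolov--Segal \cite{NS07} on finitely generated profinite groups. Here, compact generation of the ambient group replaces finite generation of the profinite group.

\begin{proposition}\label{prop:locally_normal}
Let $P$ be a compactly generated t.d.l.c. group, $U\le P$ compact open and $M\unlhd P$ closed. Suppose that no open subgroup of $M\cap U$ is normal in $P$. Then every $N\unlhd M$ with $P=NU$ contains a non-trivial closed normal subgroup of~$U$.
\end{proposition}

\begin{proof}
Choose a compact symmetric generating set $X\supseteq U$ of $P$ with $UXU=X$. Since $P=NU$, we have $X=\Sigma U$ for some $\Sigma=\{s_{1},\ldots,s_{m}\}\subseteq N$ with $1\in\Sigma$. Define open subgroups $U_{2}\le U_{1}\le U$ by
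\begin{displaymath}
 U_{1}:=\bigcap\nolimits_{s\in\Sigma}sUs^{-1}\quad\text{and}\quad U_{2}:=\bigcap\nolimits_{s\in\Sigma}s^{-1}U_{1}s.
\end{displaymath}
Further, consider the continuous map
\begin{displaymath}
 \Phi:(M\cap U)^{m}\to P,\ (u_{1},\ldots,u_{m})\mapsto\prod\nolimits_{i=1}^{m}u_{i}^{-1}s_{i}u_{i}s_{i}^{-1}.
\end{displaymath}
Its image $Y$ is compact, and contained in $N$ because $N\unlhd M$. We show that $Y$ contains a non-trivial normal subgroup of $U$. Taking its closure then ends the proof.

Let $\calW$ be the set of open subgroups of $M\cap U_{2}$ that are normal in $U$. It is a basis of identity neighbourhoods in $M$. Given $W\in\calW$, put $W_{0}:=W$ and
\begin{displaymath}
 W_{j+1}:=\langle gW_{j}g^{-1}\mid g\in X\rangle=\langle sW_{j}s^{-1}\mid s\in\Sigma\rangle.
\end{displaymath}
The two expressions agree since, inductively, $U$ normalizes $W_{j}$. The $W_{j}$ form an ascending chain of open subgroups of $M$. Their union is normal in $P$, and hence not contained in $U$. So there is a largest $n$ with $W_{n}\le U_{1}$. Then $W_{n}\not\le U_{2}$, and in particular $n\ge 1$. We claim that
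\begin{equation}\label{eq:approx}
 W_{n}\subseteq\Phi\big((W_{n-1})^{m}\big)\,W_{j}\quad\text{for all } j\in\{0,\ldots,n\}.
\end{equation}
This is clear for $j=n$, and we argue by descending induction. Let $j<n$ and suppose $w\in\Phi(u_{1},\ldots,u_{m})W_{j+1}$ with $u_{i}\in W_{n-1}$. Set $c_{i}:=u_{i}^{-1}s_{i}u_{i}s_{i}^{-1}\in W_{n}$ and $K_{i}:=s_{i}W_{j}s_{i}^{-1}\le W_{n}$. The group $K_{i}$ is normalized by $s_{i}Us_{i}^{-1}\ge U_{1}\ge W_{n}$. Hence $W_{j+1}=K_{1}\cdots K_{m}$ and
\begin{displaymath}
 w\in c_{1}\cdots c_{m}K_{1}\cdots K_{m}=c_{1}K_{1}\cdots c_{m}K_{m}.
\end{displaymath}
Write $w=\prod_{i}c_{i}s_{i}v_{i}s_{i}^{-1}$ with $v_{i}\in W_{j}$. Then $u_{i}v_{i}\in W_{n-1}$ and, as $W_{j}\unlhd W_{n}$,
\begin{displaymath}
 \Phi(u_{1}v_{1},\ldots,u_{m}v_{m})=\prod\nolimits_{i=1}^{m}v_{i}^{-1}c_{i}s_{i}v_{i}s_{i}^{-1}\in wW_{j}.
\end{displaymath}
This proves \eqref{eq:approx}. In particular, $W_{n}\subseteq YW$.

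Now let $Z_{W}$ be the set of those $w\in(M\cap U)\setminus U_{2}$ whose normal closure in $U$ lies in $YW$. It contains $W_{n}\setminus U_{2}$, so it is non-empty. It is a union of cosets of $W$, hence closed in $M\cap U$. Finally, $Z_{W'}\subseteq Z_{W}$ whenever $W'\le W$. By compactness, some $w$ lies in all $Z_{W}$. Then $w\neq 1$, and its normal closure in $U$ lies in $\bigcap_{W\in\calW}YW=Y$.
\end{proof}

\begin{corollary}\label{cor:criterion}
Let $G$ be a non-discrete, compactly generated, topologically simple t.d.l.c. group. Then $G$ is simple if and only if every infinite commensurated compact subgroup of $G$ is open.
\end{corollary}

\begin{proof}
By \cite[Section 1.3 and Corollary D]{CRW17}, the equivalence holds as soon as every non-trivial normal subgroup $N$ of $G$ contains an infinite compact subgroup with open normalizer. As $N$ is dense, Proposition \ref{prop:locally_normal} applies to $P=M=G$. The resulting subgroup is infinite because $\QZ(G)$ is trivial \cite[Theorem A]{CRW17}.
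\end{proof}

\subsection{Normal Closures}

The next proposition is the only place where we need a tree. It should be compared with \cite[Proposition B.1]{CRW17}, which also exploits the transitivity of normal subgroups of the local action.

\begin{proposition}\label{prop:closure}
Let $T$ be a locally finite tree and let $H\le\Aut(T)$ be closed and locally semiprimitive. Further, let $e=(x,y)$ be an edge and $L\unlhd H_{e}$ closed. Then the normal closure of $L$ in $\Hp$ is closed.
\end{proposition}

\begin{proof}
For $z\in\{x,y\}$ and a closed subgroup $K\unlhd H_{e}$, let $K^{z}$ denote the normal closure of $K$ in $H_{z}$. We say that $K$ is \emph{$z$-stable} if $K^{z}\cap H_{e}=K$.

\begin{enumerate}[(1)]
 \item\label{item:closure_1} The group $K^{z}$ is compact. Hence $K^{z}\cap H_{e}$ is closed, and it is $z$-stable.

 Let $J\le H_{e}$ be the kernel of the action of $H_{z}$ on $E(z)$. The group $K$ has finitely many $H_{z}$-conjugates $K_{1},\ldots,K_{d}$, all normalized by $J$. So the product $K_{0}$ of the groups $K_{i}\cap J$ is a compact normal subgroup of $H_{z}$. The image of $K_{1}\cup\cdots\cup K_{d}$ in $H_{z}/K_{0}$ is a finite, conjugation-invariant set of elements of finite order. By Dicman's lemma \cite[14.5.7]{Rob96}, such a set generates a finite group. Thus $K^{z}$ is a finite union of cosets of $K_{0}$.

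 \item\label{item:closure_2} If $K$ is $z$-stable and acts non-trivially on $E(z)$, then every closed $K'\unlhd H_{e}$ containing $K$ is $z$-stable.

 The action of $K^{z}$ on $E(z)$ is not semiregular, hence transitive. Therefore, $H_{z}=K^{z}H_{e}$ normalizes $K^{z}K'$, and $K^{z}K'\cap H_{e}=(K^{z}\cap H_{e})K'=K'$.
\end{enumerate}

Put $L_{0}:=L$ and $L_{n+1}:=L_{n}^{z_{n}}\cap H_{e}$, where $z_{n}$ alternates between $x$ and $y$. By \ref{item:closure_1}, this is an ascending chain of closed normal subgroups of $H_{e}$. They all have the same normal closure $N$ in $\Hp$.

Suppose first that all $L_{n}$ act trivially on $E(x)$ and $E(y)$. Then $L_{n+1}=L_{n}^{z_{n}}$ for all $n$. So $\bigcup_{n}L_{n}$ is normalized by $\langle H_{x},H_{y}\rangle=\Hp$. It fixes $e$, hence every edge, and we conclude that $N$ is trivial.

Otherwise, some $L_{n}$ acts non-trivially on, say, $E(x)$. Increasing $n$, we may assume that $z_{n-1}=x$, so $L_{n}$ is $x$-stable. Then $K:=L_{n+1}$ is $y$-stable by construction and $x$-stable by \ref{item:closure_2}. Thus $H_{e}/K$ embeds into both $H_{x}/K^{x}$ and $H_{y}/K^{y}$, and the decomposition $\Hp=H_{x}\ast_{H_{e}}H_{y}$ yields
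\begin{displaymath}
 \Hp/N\cong(H_{x}/K^{x})\ast_{H_{e}/K}(H_{y}/K^{y}).
\end{displaymath}
The factors of an amalgamated free product embed into it. Hence $N\cap H_{x}=K^{x}$, which is compact. Since $H_{x}$ is open, $N$ is closed.
\end{proof}

\subsection{The Subquotient $\Hi/\QZ(\Hi)$}

We now combine the above.

\begin{theorem}\label{thm:structure}
Let $T$ be a locally finite tree and let $H\le\Aut(T)$ be closed, non-discrete and locally semiprimitive. Then
\begin{enumerate}[(i)]
 \item\label{item:structure_normal} every normal subgroup of $H$ is contained in $\QZ(H)$ or contains $\Hi$,
 \item\label{item:structure_perfect} $\Hi$ is perfect, and
 \item\label{item:structure_product} $\Hi/\QZ(\Hi)$ is, as a topological group, the direct product of finitely many $H$-conjugate, non-discrete, compactly generated, simple groups.
\end{enumerate}
\end{theorem}

\begin{proof}
For \ref{item:structure_normal}, suppose that $N\unlhd H$ is not contained in $\QZ(H)$, and fix an edge $e$. By Theorem \ref{thm:bm}, the group $N$ has finitely many orbits on edges. So the open subgroup $P:=NH_{e}$ has finite index in $H$ and is compactly generated. No open subgroup of $H_{e}$ is normal in $P$: The intersection of its finitely many $H$-conjugates would be open and fix every edge, whereas $H$ is non-discrete. By Proposition \ref{prop:locally_normal} with $M=P$ and $U=H_{e}$, the group $N$ contains a non-trivial closed subgroup $L\unlhd H_{e}$. The normal closure of $L$ in $\Hp$ lies in $N$, does not act freely on edges, and is closed by Proposition \ref{prop:closure}. By Theorem \ref{thm:bm} applied to $\Hp$, it contains $(\Hp)^{(\infty)}=\Hi$.

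As to \ref{item:structure_perfect}, the group $[\Hi,\Hi]\unlhd H$ is dense in $\Hi$ and hence non-discrete. So it equals $\Hi$ by \ref{item:structure_normal}.

For \ref{item:structure_product}, put $Z:=\QZ(\Hi)$, $\overline{H}:=H/Z$ and $S:=\Hi/Z$. Since $Z=\QZ(H)\cap\Hi$, part \ref{item:structure_normal} shows that
\begin{equation}\label{eq:minimal}
 \text{the only non-trivial normal subgroup of $\overline{H}$ contained in $S$ is $S$.}
\end{equation}
Let $M_{1},\ldots,M_{r}$ be the subgroups of $S$ given by Theorem \ref{thm:bm}\ref{item:bm_minimal}. They commute pairwise, and $S=M_{1}\cdots M_{r}$ by \eqref{eq:minimal}. As $S$ is perfect, the $M_{i}$ are non-abelian and so have trivial center. Hence multiplication $M_{1}\times\cdots\times M_{r}\to S$ is a continuous bijective homomorphism of $\sigma$-compact locally compact groups. By the open mapping theorem, it is a topological isomorphism. The $M_{i}$ are therefore compactly generated and non-discrete, because $S$ is.

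It remains to show that every non-trivial $N\unlhd M_{1}$ equals $M_{1}$. The normalizer $\overline{H}_{1}$ of $M_{1}$ in $\overline{H}$ is closed of finite index, so it contains a compact open subgroup $U$ of $\overline{H}$. The group $P:=M_{1}U$ is compactly generated, and $P=NU$ as $N$ is dense in $M_{1}$. By Proposition \ref{prop:locally_normal} with $M=M_{1}$, the group $N$ contains a non-trivial normal subgroup of $U$. Let $N_{1}\le N$ be the normal closure of this subgroup in $M_{1}$. Then $N_{1}$ is normalized by $SU$, which is open and cocompact, hence of finite index in $\overline{H}$. So $N_{1}$ has finitely many $\overline{H}_{1}$-conjugates. Their intersection $N_{2}$ is non-trivial, because any two non-trivial normal subgroups of $M_{1}$ intersect non-trivially. Since $N_{2}\unlhd\overline{H}_{1}$, the normal closure of $N_{2}$ in $\overline{H}$ is the direct product of one conjugate of $N_{2}$ in each $M_{i}$. It equals $S$ by \eqref{eq:minimal}. Thus $M_{1}=N_{2}\le N$.
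\end{proof}

\begin{corollary}\label{cor:graphs}
Let $\Gamma$ be a locally finite, connected graph and let $H\le\Aut(\Gamma)$ be closed, non-discrete and locally semiprimitive. Then $H$ has a smallest non-discrete normal subgroup $H^{\flat}$. It is perfect and dense in $\Hi$, and the abstract group $H^{\flat}/(H^{\flat}\cap\QZ(H))$ is a finite direct product of simple groups.
\end{corollary}

\begin{proof}
Let $\rho:\widetilde{H}\to H$ be as in Section \ref{sec:graphs} and set $H^{\flat}:=\rho(\widetilde{H}^{(\infty)})$. This group is non-discrete and perfect. By Theorem \ref{thm:structure} applied to $\widetilde{H}$, it lies in every non-discrete normal subgroup of $H$, in particular in $\Hi$. Its closure contains $\Hi$ by Theorem \ref{thm:bm}\ref{item:bm_infty}. Finally, $\rho$ induces an isomorphism from $\widetilde{H}^{(\infty)}/\QZ(\widetilde{H}^{(\infty)})$ onto $H^{\flat}/(H^{\flat}\cap\QZ(H))$, given that $\rho^{-1}(\QZ(H))=\QZ(\widetilde{H})$.
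\end{proof}

\section{Sharpness}\label{sec:sharp}

In this section, we show that neither semiprimitivity nor the tree can be dispensed with in Theorem \ref{thm:structure}.

\subsection{Local Actions That Are Not Semiprimitive}

We use a graph of lamplighter type. The idea of taking many copies of an intransitive, non-semiregular normal subgroup goes back to \cite{PSV12}.

\begin{theorem}\label{thm:local_sharp}
Let $F$ be a transitive permutation group of finite degree $d\ge 3$ that is not semiprimitive. Then there is a closed, vertex-transitive group $H\le\Aut(T_{d})$ with local action $F$ such that $\QZ(H)$ is non-discrete and $\Hi$ is not cocompact.
\end{theorem}

\begin{proof}
Say $F\le\Sym(\Omega)$. Let $N\unlhd F$ be intransitive and not semiregular, and let $I$ be its set of orbits. Enlarging $N$, we may assume that it is the kernel of the action of $F$ on $I$. Let $X$ be the Cayley graph of the free product $\ast_{i\in I}\,\bbZ/2\bbZ$, an infinite tree with edges labelled by $I$. The infinite, residually finite group
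\begin{displaymath}
 \Delta:=\big(\ast_{i\in I}\,\bbZ/2\bbZ\big)\rtimes(F/N)
\end{displaymath}
acts faithfully and vertex-transitively on $X$. An element $\delta\in\Delta$ permutes the labels by its image $\bar{\delta}\in F/N$, and each vertex stabilizer maps isomorphically onto $F/N$.

Choose a base point in each orbit $i\in I$. Let $c$ be a vertex or geometric edge of $X$. For a vertex $v\neq c$, let $i(v,c)$ be the label of the edge at $v$ that points towards $c$, and $\omega(v,c)\in i(v,c)$ its base point. A \emph{configuration at $c$} is a map $f:V(X)\setminus\{c\}\to\Omega$ such that $f(v)\in i(v,c)$ for all $v$ and $f(v)=\omega(v,c)$ for all but finitely many $v$.

Define a graph $\Gamma$ as follows. Its vertices are the pairs $(x,f)$ of a vertex of $X$ and a configuration at it. Its geometric edges are the pairs $(e,f)$ of a geometric edge of $X$ and a configuration at it. If $e$ has endpoints $x$ and $y$, then $(e,f)$ joins the restrictions of $f$ to configurations at $x$ and $y$. The edges at $(x,f)$ correspond to the possible values at $x$, that is, to $\Omega$. The graph $\Gamma$ is connected, since the value at any vertex $v$ can be changed by walking to $v$ and back.

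Fix $b\in V(X)$. Let $G$ be the set of pairs $(\delta,(\sigma_{v})_{v})\in\Delta\times F^{V(X)}$ such that all $\sigma_{v}$ lie in the coset $\bar{\delta}$, and $\sigma_{v}\omega(v,b)=\omega(\delta v,\delta b)$ for all but finitely many $v$. The last condition does not depend on $b$. Hence $G$ is a group, acting faithfully on $\Gamma$ by
\begin{displaymath}
 (c,f)\mapsto(\delta c,f'),\quad\text{where}\quad f'(\delta v):=\sigma_{v}f(v).
\end{displaymath}
Since $N$ is transitive on each $i\in I$, the group $G$ maps onto $\Delta$, is vertex-transitive and has local action $F$. The stabilizer of $(x,f)$ is a closed subset of the compact space $\Delta_{x}\times F^{V(X)}$ and acts continuously. Thus $G$ is closed in $\Aut(\Gamma)$, its vertex stabilizers carry the product topology, and the kernel of $G\to\Delta$ is open.

This kernel contains a copy $N^{(v)}$ of $N$ in each coordinate $v$. It is centralized by the open subgroup of those elements of the kernel with $\sigma_{v}=1$. So $N^{(v)}\le\QZ(G)$. The stabilizers of $f(v)$ in $N^{(v)}$ $(v\neq x)$ are non-trivial, fix $(x,f)$, and tend to the identity as $v$ leaves finite sets. Hence $\QZ(G)$ is non-discrete.

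Now let $H:=\widetilde{G}\le\Aut(T_{d})$. By Section \ref{sec:graphs}, its quasi-center is non-discrete. Moreover, $\Hi$ lies in the kernel of the continuous surjection from $H$ onto the infinite, discrete, residually finite group $\Delta$. So it is not cocompact.
\end{proof}

\subsection{Graphs That Are Not Trees}

The rest of the article proves the following.

\begin{theorem}\label{thm:graph_sharp}
There is a locally finite, connected graph $\Gamma$ and a closed, non-discrete group $H\le\Aut(\Gamma)$ with $\QZ(H)=\{1\}$ which is locally
\begin{enumerate}[(i)]
 \item\label{item:graph_simple} semiprimitive, and $\Hi$ is topologically simple but maps onto $\bbZ_{p}/\bbZ$.
 \item\label{item:graph_product} primitive, and $\Hi$ is a quasi-product of at least two topologically simple groups but has no non-trivial direct product decomposition.
\end{enumerate}
Here, $p$ is any given prime. In both cases, $\Hi$ is compactly generated and topologically characteristically simple.
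\end{theorem}

We let a group $K\cong\bbZ_{p}$ of field automorphisms act diagonally on a variant of Smith's box product \cite{Smi17}, and arrange for a topological generator of $K$ to become a product of commutators. Field automorphisms are used to construct quasi-products of a different kind in \cite[Appendix II]{CM11}. Relaxing the prescribed local action while keeping the open subgroups small is in the spirit of \cite{LB16}.

\subsubsection{The Local Data}

Let $\bbF:=\bbF_{p}(\!(t)\!)$, $\calO:=\bbF_{p}[\![t]\!]$ and $L:=\PGL(2,\bbF)$. Let $Y$ be the set of geometric edges of the Bruhat--Tits tree of $L$, see \cite[Chapter II]{Ser03}, and let $y_{0}\in Y$ join the classes of the lattices $\calO\oplus\calO$ and $\calO\oplus t\calO$. The subgroup $L^{\circ}\le L$ preserving the bipartition has index $2$, and the involution
\begin{displaymath}
 \tau:=\begin{bmatrix}0&1\\t&0\end{bmatrix}\in L\setminus L^{\circ}
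\end{displaymath}
inverts $y_{0}$. We have $L=\langle\PGL(2,\calO),\tau\rangle$. The stabilizer of $y_{0}$ in $L^{\circ}$ lies in $\PGL(2,\calO)$, and the latter acts on its orbit of $y_{0}$ like $\PGL(2,\bbF_{p})$ on the projective line. The infinite simple group $L':=\PSL(2,\bbF)$ is transitive on $Y$ and lies in every non-trivial normal subgroup of $L$.

The \emph{Nottingham group} consists of the continuous automorphisms of $\bbF$ that send $t$ into $t+t^{2}\calO$. By a theorem of Camina \cite{Cam97}, it contains every finitely generated pro-$p$ group as a closed subgroup. Fix a closed subgroup $\Pi$ isomorphic to the Heisenberg group over $\bbZ_{p}$, with standard topological generators $\alpha$ and $\beta$. Put
\begin{displaymath}
 \kappa:=[\alpha,\beta]=[\alpha^{-1},\beta^{-1}],\quad D:=\langle\alpha,\beta\rangle\quad\text{and}\quad K:=\overline{\langle\kappa\rangle}\cong\bbZ_{p}.
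\end{displaymath}
Then $K$ is central in $\Pi$ and $D\cap K=\langle\kappa\rangle$.

The group $J:=L\rtimes\Pi$ acts on $Y$ transitively, with compact open stabilizers. The action is faithful, since only the identity of $J$ fixes the projective line over $\bbF$ pointwise. Hence $J$ is a closed subgroup of $\Sym(Y)$ whose point stabilizers have finite orbits. The subgroup $\Pi$ normalizes $\PGL(2,\calO)$ and fixes its orbit of $y_{0}$ pointwise. Also, $J/L^{\circ}\cong\bbZ/2\bbZ\times\Pi$, so $\tau$ and $K$ are central modulo $L^{\circ}$.

\subsubsection{An Auxiliary Tree}

A \emph{line of type $i$} in $Y^{5}$ is a subset obtained by fixing all coordinates but the $i$-th. Let $\bbT$ be the universal covering tree of the incidence graph of the points and lines of $Y^{5}$. We call its vertices points and lines too. Points have valency $5$, and the neighbours of a line are identified with $Y$ via the free coordinate. So every $g\in\Aut(\bbT)$ maps lines to lines and has a local action $\sigma(g,v)\in\Sym(Y)$ at each line $v$. It satisfies $\sigma(gh,v)=\sigma(g,hv)\sigma(h,v)$.

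Fix a point $o$ above $(y_{0},\ldots,y_{0})$. Let $v_{i}$ be its neighbour of type $i$, and let the \emph{branch} $O_{i}$ be the component of $\bbT\setminus\{o\}$ containing $v_{i}$. The group $J\wr S_{5}$ acts on the incidence graph. We regard
\begin{enumerate}[(a)]
 \item $Q_{0}:=\langle\tau\rangle\wr S_{5}$ as a subgroup of $\Aut(\bbT)$ by taking the lifts that fix $o$,
 \item $L$, acting in the first coordinate, as a subgroup of $\Aut(\bbT)$ by taking the lifts that fix $v_{1}$, and
 \item $(\nu,\ldots,\nu)$ for $\nu\in\Pi$ as the element $\hat{\nu}\in\Aut(\bbT)$ given by the lift that fixes $o$.
\end{enumerate}
These conventions agree on elements that fix the images of both $o$ and $v_{1}$. Thus $\tau\in L\cap Q_{0}$, and $L$ commutes with the elements of $S_{5}$ that fix $1$. The local action of any of these lifts at a line depends only on the type of the line. Finally, let $\nu_{i}$ be the automorphism that agrees with $\hat{\nu}$ on $O_{i}$ and is trivial elsewhere. Then $\hat{\nu}=\nu_{1}\cdots\nu_{5}$ and $s\nu_{i}s^{-1}=\nu_{s(i)}$ for $s\in S_{5}$.

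Let $\calG$ be the set of those $g\in\Aut(\bbT)$ for which there is $k\in K$ with $\sigma(g,v)\in LDk$ for all lines $v$. Since $LD\unlhd LDK$ and $LD\cap K=\langle\kappa\rangle$, this is a group and
\begin{displaymath}
 \chi:\calG\to K/\langle\kappa\rangle\cong\bbZ_{p}/\bbZ,\ g\mapsto k\langle\kappa\rangle
\end{displaymath}
is a homomorphism. Further, let $\calU\le\calG$ consist of those $g$ which preserve the type of every line and for which there is $\varepsilon(g)\in K$ with $\sigma(g,v)\in L^{\circ}\varepsilon(g)$ for all lines $v$. Then $\calU$ is closed in $\Aut(\bbT)$, and $\varepsilon:\calU\to K$ is a continuous homomorphism which induces $\chi$. Define
\begin{displaymath}
 C:=\calU_{o}\quad\text{and}\quad A_{0}:=\{g\in\calU_{v_{1}}\mid\sigma(g,v_{1})\in\PGL(2,\calO)K\}.
\end{displaymath}
As point stabilizers in $J$ have finite orbits, induction on the distance from $o$ shows that $C$ has finite orbits on $\bbT$. So $C$ is profinite. It contains $\hat{k}$ for all $k\in K$, with $\varepsilon(\hat{k})=k$. The group $A_{0}$ contains $\PGL(2,\calO)$, its stabilizer of $o$ is $C$, and it acts on $A_{0}/C$ like $\PGL(2,\bbF_{p})$ on the projective line. In particular, $A_{0}$ is profinite too.

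Now set $\theta:=\alpha_{3}\beta_{4}\in\calG$.

\begin{lemma}\label{lem:normalize}
Both $\theta$ and $Q_{0}$ normalize $C$ and preserve $\varepsilon|_{C}$. Also, $[\theta,\tau]\in C$.
\end{lemma}

\begin{proof}
Let $h\in Q_{0}\cup\{\theta\}$ and $g\in C$. Then $hgh^{-1}$ fixes $o$ and preserves types. The local action $\sigma(h,v)$ depends only on the type and the branch of $v$, both of which are preserved by $g$. Since $K$ is central modulo $L^{\circ}$, we obtain
\begin{displaymath}
 \sigma(hgh^{-1},hv)=\sigma(h,v)\sigma(g,v)\sigma(h,v)^{-1}\in L^{\circ}\varepsilon(g).
\end{displaymath}
Both $\theta$ and $\tau$ fix $o$ and preserve types and branches. Hence $\sigma([\theta,\tau],v)$ equals $[\sigma(\theta,v),\sigma(\tau,v)]$, which lies in $L^{\circ}$ because $\tau$ is central modulo $L^{\circ}$.
\end{proof}

Note that $C\cap Q_{0}$ is trivial. We define
\begin{displaymath}
 A:=\theta A_{0}\theta^{-1},\quad B:=C\rtimes Q_{0}\quad\text{and}\quad G:=\langle A,B\rangle\le\calG.
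\end{displaymath}
By Lemma \ref{lem:normalize}, we have $A_{o}=C$. Moreover, $\theta g\theta^{-1}\mapsto\varepsilon(g)$ extends $\varepsilon|_{C}$ to a continuous homomorphism $\varepsilon:A\to K$. It induces $\chi$ and vanishes on $\theta\PGL(2,\calO)\theta^{-1}$. Since $\theta\tau\theta^{-1}\in B$, the group $G$ contains $\theta L\theta^{-1}$.

\begin{lemma}\label{lem:centralizers}
Retain the above notation.
\begin{enumerate}[(i)]
 \item\label{item:subnormal} A non-trivial subnormal subgroup of $G$ preserves no proper non-empty subtree of $\bbT$ and has trivial centralizer in $\Aut(\bbT)$.
 \item\label{item:open} Every open subgroup of $C_{0}:=\ker\varepsilon|_{C}$ has trivial centralizer in $\Aut(\bbT)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The groups $B$ and $\theta L\theta^{-1}$ are transitive on the neighbours of $o$ and $v_{1}$ respectively. So $G$ is locally transitive on $\bbT$, and preserves neither a proper non-empty subtree nor an end. On a tree that is not a line, this property passes to non-trivial normal subgroups \cite[Lemme 4.4]{Tit70}, and hence to non-trivial subnormal ones. An automorphism of $\bbT$ has an axis or a non-empty tree of fixed vertices, and its centralizer preserves this subtree. This proves \ref{item:subnormal}.

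For \ref{item:open}, let $c$ be a point and $O$ a component of $\bbT\setminus\{c\}$ with $o\notin O$. Say $O$ contains the neighbour of $c$ of type $i$. Pick a non-trivial element of $L^{\circ}$ which fixes the $i$-th coordinate of $c$. Let it act in the $i$-th coordinate, take the lift that fixes $c$, and restrict this lift to $O$. Extending by the identity, we obtain a non-trivial element of $C_{0}$ supported in $O$. Now, every non-trivial $g\in\Aut(\bbT)$ moves some end. So there are components $O$ as above with $gO\cap O=\emptyset$ that avoid any given finite set. Thus every open subgroup of $C_{0}$ contains an element that does not commute with $g$.
\end{proof}

The twist by $\theta$ serves the following purpose.

\begin{lemma}\label{lem:kappa}
Every normal subgroup $N$ of $G$ that contains $\theta L'\theta^{-1}$ contains $\hat{\kappa}$.
\end{lemma}

\begin{proof}
Pick $a\in L'$ with $ay_{0}\neq y_{0}$. Then $aO_{i}\subseteq O_{1}$ for all $i\neq 1$. The transposition $s:=(2\,3)\in S_{5}$ commutes with $a$, and $s\theta s^{-1}=\theta\delta$ where $\delta:=\alpha_{3}^{-1}\alpha_{2}$. The element $g_{1}:=a\delta a^{-1}$ is supported in $O_{1}$, so $\theta$ commutes with both $g_{1}$ and $\delta$. Hence $N$ contains
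\begin{displaymath}
 f:=[\theta a\theta^{-1},s]=\theta a\theta^{-1}\cdot\theta\delta a^{-1}\delta^{-1}\theta^{-1}=g_{1}\alpha_{2}^{-1}\alpha_{3}.
\end{displaymath}
Carrying out the same computation for $(2\,4)$ and conjugating the result by $(1\,5)$, we see that $N$ also contains an element $f'=g_{5}\beta_{2}^{-1}\beta_{4}$ with $g_{5}$ supported in $O_{5}$. The supports of $f$ and $f'$ meet only in $O_{2}$. Therefore, $\kappa_{2}=[\alpha_{2}^{-1},\beta_{2}^{-1}]=[f,f']\in N$. Conjugating by $S_{5}$, we conclude that $\hat{\kappa}=\kappa_{1}\cdots\kappa_{5}\in N$.
\end{proof}

\subsubsection{The Graphs}

Let $Q$ be a finite group with subgroups $Q_{0}$ and $R$ such that $Q=RQ_{0}$ and $R\cap Q_{0}=\{1\}$. We make the following choices.
\begin{enumerate}[(i)]
 \item For Theorem \ref{thm:graph_sharp}\ref{item:graph_simple}, let $Q:=Q_{0}$ and $R:=\{1\}$.
 \item For Theorem \ref{thm:graph_sharp}\ref{item:graph_product}, let $Q:=\Sym(Q_{0})$, which contains $Q_{0}$ as a regular subgroup, and let $R$ be a point stabilizer.
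\end{enumerate}
The group $G^{R}\rtimes\Sym(R)$ acts faithfully on the forest $R\times\bbT$. We write $G_{r}$ for the copy of $G$ that acts on $\{r\}\times\bbT$. The group $Q$ embeds into this wreath product via
\begin{displaymath}
 q(r,w):=(r',q'w),\quad\text{where } qr=r'q' \text{ with } r'\in R \text{ and } q'\in Q_{0}.
\end{displaymath}
Here, $R$ acts by translation in the first coordinate, and $Q_{0}$ acts on $\{1\}\times\bbT$ as before.

Let $A^{\ast}\le A^{R}$ and $C^{\ast}\le C^{R}$ be the closed subgroups of those tuples $(g_{r})_{r}$ for which $\varepsilon(g_{r})$ does not depend on $r$. By Lemma \ref{lem:normalize}, the group $Q$ normalizes $C^{\ast}$. Define
\begin{displaymath}
 H_{x}:=A^{\ast}\rtimes R,\quad H_{y}:=C^{\ast}\rtimes Q,\quad H_{e}:=C^{\ast}\rtimes R\quad\text{and}\quad H:=\langle H_{x},H_{y}\rangle.
\end{displaymath}
The group $H_{y}$ preserves $R\times\{o\}$, and the stabilizer of this set in $H_{x}$ is $H_{e}$. Hence $H_{x}\cap H_{y}=H_{e}$, which is open in both profinite groups $H_{x}$ and $H_{y}$. Let $\Gamma$ be the coset graph with vertices $H/H_{x}\sqcup H/H_{y}$ and geometric edges $H/H_{e}$. It is locally finite and connected. We record three observations.

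\begin{enumerate}[(1)]
 \item\label{item:obs_chi} For an element of $H$ with components $(g_{r})_{r}\in G^{R}$, the value $\chi(g_{r})$ does not depend on $r$, as this is true for the generators. We thus obtain a homomorphism $\chi:H\to K/\langle\kappa\rangle$ which vanishes on all elements with a trivial component.
 \item\label{item:obs_normal} The stabilizer of $\{r\}\times\bbT$ in $H$ induces the whole of $G$ on this tree. For $r=1$, this is because it contains $A^{\ast}$, $C^{\ast}$ and $Q_{0}$. For other $r$, conjugate by $R$. Hence, if $N\unlhd H$, then $N\cap G_{r}\unlhd G_{r}$. Likewise, a subnormal subgroup of $H$ contained in $G^{R}$ projects to a subnormal subgroup of $G_{r}$.
 \item\label{item:obs_simple} The normal subgroup $H\cap G_{r}$ of $G_{r}$ contains $\theta\PGL(2,\calO)\theta^{-1}$ and is normalized by $\theta L\theta^{-1}$. So it contains $\theta L'\theta^{-1}$.
\end{enumerate}

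\begin{proposition}\label{prop:graph}
The group $H$ is a closed, non-discrete subgroup of $\Aut(\Gamma)$ with trivial quasi-center. It is locally semiprimitive in case (i) and locally primitive in case (ii).
\end{proposition}

\begin{proof}
Suppose that $n\in H$ acts trivially on $\Gamma$. Then $n$ lies in all conjugates of $H_{e}$, so it preserves all $H$-translates of $R\times\{o\}$. For $h\in H\cap G_{r}$ with $ho\neq o$, the only element of $h(R\times\{o\})$ outside $R\times\{o\}$ is $(r,ho)$, which is therefore fixed by $n$. Thus $n$ preserves $\{r\}\times\bbT$ and fixes the $(H\cap G_{r})$-orbit of $(r,o)$ pointwise. This orbit spans $\{r\}\times\bbT$ by \ref{item:obs_simple} and Lemma \ref{lem:centralizers}\ref{item:subnormal}. Hence $n=1$.

Transport the profinite topologies to all vertex stabilizers by conjugation. Every edge stabilizer is then open in the stabilizers of both its endpoints, with the same induced topology. By induction along paths, $H_{x}$ and $H_{y}$ act continuously on $\Gamma$. Being compact, they embed topologically into $\Aut(\Gamma)$. Thus $H$ is closed and non-discrete.

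An element of $\QZ(H)$ centralizes $W^{R}$ for some open subgroup $W\le C_{0}$. As $W$ is non-trivial, the element lies in $G^{R}$. Its components are trivial by Lemma \ref{lem:centralizers}\ref{item:open}.

The local action of $H_{x}$ is the product action of $\PGL(2,\bbF_{p})\wr R$ on $(A/C)^{R}$. It is primitive by \cite[Lemma 2.7A]{DM96}, because $\PGL(2,\bbF_{p})$ is primitive and not regular, and $R$ is transitive. The local action of $H_{y}$ is that of $Q$ on $Q/R$. It is regular in case (i) and a full symmetric group in case (ii).
\end{proof}

\begin{proposition}\label{prop:chi}
We have $\Hi\le G^{R}$ and $\Hi\cap G_{r}\neq\{1\}$ for all $r\in R$. Moreover, $\chi(\Hi)=K/\langle\kappa\rangle$.
\end{proposition}

\begin{proof}
The subgroup $H\cap G^{R}$ has finite index in $H$ and contains the open subgroup $C^{\ast}$, so it contains $\Hi$. An infinite simple subgroup of $H$ lies in every finite-index subgroup. Hence $\Hi\cap G_{r}$ contains $\theta L'\theta^{-1}$ by \ref{item:obs_simple}, and therefore $\hat{\kappa}$ by \ref{item:obs_normal} and Lemma \ref{lem:kappa}. Consequently, $\Hi$ contains the constant tuple $(\hat{\kappa})_{r}\in C^{\ast}$. Since $\Hi$ is closed and $k\mapsto(\hat{k})_{r}$ is a continuous homomorphism from $K$ to $C^{\ast}$, it contains $(\hat{k})_{r}$ for all $k\in K$. The value of $\chi$ on this element is $k\langle\kappa\rangle$.
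\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph_sharp}]
By Proposition \ref{prop:graph} and Theorem \ref{thm:bm}, the group $\Hi$ is non-discrete, compactly generated and has trivial quasi-center. Furthermore, it lies in every non-trivial closed normal subgroup of $H$, so it is topologically characteristically simple. Let $M_{1},\ldots,M_{m}$ be its minimal non-trivial closed normal subgroups. They are topologically simple and commute pairwise. Their product is normal in $H$ and hence dense in $\Hi$. As $\Hi$ has trivial center, so do the $M_{i}$. Thus $\Hi$ is their quasi-product.

In case (i), we have $H=G$, and the $M_{i}$ are subnormal in $G$. So $m=1$ by Lemma \ref{lem:centralizers}\ref{item:subnormal}. That is, $\Hi$ is topologically simple. It maps onto $K/\langle\kappa\rangle\cong\bbZ_{p}/\bbZ$ by Proposition \ref{prop:chi}.

In case (ii), we have $|R|\ge 2$, and the groups $\Hi\cap G_{r}$ are commuting non-trivial normal subgroups of $\Hi$. Hence $\Hi$ is not topologically simple, and $m\ge 2$. Suppose that $\Hi=N_{1}\times N_{2}$ with $N_{1}$ and $N_{2}$ non-trivial. Choose $r\in R$ such that $N_{1}$ projects non-trivially to $G_{r}$. This projection is subnormal by \ref{item:obs_normal}, so $N_{2}$ projects trivially to $G_{r}$ by Lemma \ref{lem:centralizers}\ref{item:subnormal}. By \ref{item:obs_chi}, the map $\chi$ vanishes on $N_{2}$. By symmetry, it also vanishes on $N_{1}$. This contradicts Proposition \ref{prop:chi}.
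\end{proof}

In both examples, $H$ has two orbits on the vertices of $\Gamma$. We leave the following question open.

\begin{question}
Does Theorem \ref{thm:structure} hold on all locally finite, connected graphs when $H$ is assumed to be vertex-transitive and locally primitive?
\end{question}

\end{document}
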